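\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Denjoy's theorem fails for smooth quasi-periodically forced flows on $S^1$ at every Diophantine frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quasi-periodically forced equation
$$\dot x=v(t,\omega t,x),\qquad x\in S^1,$$
when $1$, $\omega$ and the rotation number $\rho$ are rationally independent. We show that smoothness of $v$ does not make the flow minimal, in contrast with Denjoy's theorem for periodic forcing. For every Diophantine $\omega$ and every such $\rho$, there is a $C^\infty$ equation whose flow is semiconjugate to a minimal linear flow on the three-torus and whose minimal set has Cantor sets as generic fibres. There are also non-minimal $C^\infty$ examples with unbounded deviations from constant rotation. For suitable $\rho$, both kinds occur at every irrational $\omega$.

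In the opposite direction, for each irrational $\rho$ and Baire generic $\omega$, every $C^2$ equation generates a minimal flow. Thus the forced Denjoy theorem is true at a generic frequency and false at almost every frequency. The counterexamples are also realized in scalar parabolic equations on the circle.
\end{abstract}

\section{Introduction}

This paper is concerned with the equation
\begin{equation}\label{ode}
\dot x=v(t,\omega t,x),\qquad x\in \T=\R/\Z,
\end{equation}
where $\omega$ is irrational and $v:\T^3\to\R$ is smooth. It generates the skew-product flow
\begin{equation}\label{flow}
\dot\theta_1=1,\qquad \dot\theta_2=\omega,\qquad \dot x=v(\theta_1,\theta_2,x)
\end{equation}
on $\T^2\times\T$. All lifted solutions have the same \emph{rotation number} $\rho=\lim x(t)/t$. The flow has \emph{mean motion} if $x(t)-x(0)-\rho t$ is uniformly bounded. It is \emph{nonresonant} if $\rho\notin\Q+\Q\omega$.

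Forced circle flows arise as reduced systems of parabolic equations on the circle. Shen, Wang and Zhou \cite{SWZ} showed that the spatially inhomogeneous minimal sets of $u_t=u_{xx}+f(t,u,u_x)$, with $f$ almost periodic in $t$, embed residually into forced circle flows. They point out that such flows can themselves be very complicated. One would therefore like to know which minimal sets a smooth forced circle flow can have.

For periodic forcing the answer is Denjoy's theorem \cite{Denjoy}: a $C^2$ equation with irrational rotation number generates a minimal flow. For almost periodic forcing, Huang and Yi \cite{HY} proved that a minimal set is the whole phase space, or has finite fibres over a residual set of base points, or is \emph{Cantorian}. The last term means that its fibres over a residual set are Cantor sets.

For the Poincar\'e maps of \eqref{flow}, J\"ager and Stark \cite{JS} proved that nonresonance and mean motion give a semiconjugacy to a minimal translation. J\"ager and Keller \cite{JK} adapted Denjoy's distortion argument and deduced that smooth nonresonant systems are topologically transitive. They left open whether these systems are minimal. B\'eguin, Crovisier, J\"ager and Le Roux \cite{BCJL} then constructed transitive non-minimal forced \emph{homeomorphisms}, both with and without mean motion. These play the role of Denjoy's examples of low regularity. To our knowledge, the counterpart of Denjoy's theorem has remained open:
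\begin{center}
\emph{Is a sufficiently smooth nonresonant flow \eqref{flow} minimal?}
\end{center}
We answer this question below, and then comment on the results and the method.

\subsection{Statements of the main results}

Call $\omega$ \emph{Diophantine} if there are $c,\tau>0$ such that $|b\omega-a|\ge c|b|^{-\tau}$ for all integers $a$ and $b\ne0$. The first theorem gives $C^\infty$ analogues of Denjoy's examples.

\begin{theorem}\label{thm-bounded}
Let $\omega$ be Diophantine and let $\rho\notin\Q+\Q\omega$. There is $v\in C^\infty(\T^3)$ with the following properties.
\begin{itemize}
\item[(1)] The flow \eqref{flow} has rotation number $\rho$ and has mean motion. It is semiconjugate to the minimal linear flow on $\T^3$ with frequencies $(1,\omega,\rho)$.
\item[(2)] The flow is not minimal. It has a unique minimal set $M$, which is almost automorphic and Cantorian. Every fibre of $M$ is uncountable.
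\end{itemize}
\end{theorem}

Minimality also fails in the other case of the classification in \cite{JS}.

\begin{theorem}\label{thm-unbounded}
Let $\omega$ be Diophantine and let $\rho\notin\Q+\Q\omega$. There is $v\in C^\infty(\T^3)$ such that \eqref{flow} has rotation number $\rho$, does not have mean motion, and has a minimal set whose fibres over a residual set are single points.
\end{theorem}

No choice of the forcing frequency alone excludes these examples.

\begin{theorem}\label{thm-all}
For every irrational $\omega$, the conclusion of Theorem \ref{thm-bounded} holds for uncountably many $\rho\notin\Q+\Q\omega$. The same is true of Theorem \ref{thm-unbounded}.
\end{theorem}

Nevertheless, Denjoy's theorem does hold for many pairs $(\omega,\rho)$.

\begin{theorem}\label{thm-generic}
For every irrational $\rho$ there is a residual set of irrational numbers $\omega$ such that every flow \eqref{flow} with $v\in C^2(\T^3)$ and rotation number $\rho$ is minimal.
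\end{theorem}

\subsection{Remarks on the main results}

1) Fix an irrational $\rho$. By Theorems \ref{thm-bounded} and \ref{thm-generic}, the forced Denjoy theorem is false for Lebesgue almost every $\omega$ and true for generic $\omega$. In particular, some condition on $\omega$ is necessary in Theorems \ref{thm-bounded} and \ref{thm-unbounded}.

\smallskip
2) If $(\omega,\rho)$ is a Diophantine vector and $v$ is close enough to a constant, KAM theory linearizes the flow. Herman \cite{Herman} showed that this result is only local, using projective actions of $SL(2,\R)$ cocycles. Such actions have no Cantorian minimal sets \cite{BCJL}. Theorem \ref{thm-bounded} shows that a Diophantine vector and mean motion together do not even imply minimality.

\smallskip
3) For general diffeomorphisms of $\T^2$ semiconjugate to a minimal translation, McSwiggen \cite{McS} found $C^{2+\alpha}$ examples with wandering domains. Wang and Zhang \cite{WZ} found $C^\infty$ examples that are minimal but not linearizable. In the forced setting, wandering domains are ruled out by \cite{JK}. Our examples are therefore transitive, and their gaps have to be created by a different mechanism.

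\smallskip
4) The proof of Theorems \ref{thm-bounded}--\ref{thm-all} rests on the Renormalization Lemma \ref{renorm}. We fix a model map and a closed set $U$ with holes. Given a perturbation of the model, the lemma produces another one whose return map reproduces the given one on $U$, and whose corresponding orbits stay in $U$. An infinite sequence of such steps gives an orbit that never enters the holes. All perturbations belong to one class with finitely many controls, which reproduces itself exactly (Lemma \ref{copy}). This is why no Liouville approximation is needed.

\smallskip
5) Two ingredients have precedents. Berger, Gourmelon and Helfter \cite{BGH} obtain a large return map from a small perturbation by contracting, translating slightly and expanding again. Lemma \ref{plug} is a version of their device. Their general theorem does not preserve the skew-product form, so we do not use it. The orbits in Subsection \ref{sec-gate}, which follow a repelling branch and then jump, are canards; see \cite{GI} for canards on the torus.

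\smallskip
6) The construction uses cut-off functions. We do not know whether the examples can be real analytic.

\medskip
Section 2 collects known facts and the elementary tools. Section 3 proves the Renormalization Lemma, and Section 4 proves the four theorems. Section 5 gives an example for parabolic equations.

\section{Preliminaries}

Smooth means $C^\infty$, $\|\cdot\|_r$ is the $C^r$ norm, and $\{\cdot\}$ is the fractional part. We use the standard estimate $\|\Psi\circ w\|_r\le C_r(1+\|w\|_r)$ for a fixed smooth $\Psi$ and functions $w$ with values in a fixed compact set. The term $1$ can be omitted if that set is a ball about $0$ and $\Psi(0)=0$.

\subsection{Forced circle maps}

The Poincar\'e map of \eqref{flow} on $\{\theta_1=0\}$ has a lift
\begin{equation}\label{map}
F(\theta,x)=(\theta+\omega,f_\theta(x)),\qquad f_{\theta+1}=f_\theta,\quad f_\theta(x+1)=f_\theta(x)+1,\quad f_\theta'>0.
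\end{equation}
Conversely, every smooth map \eqref{map} arises from a smooth $v$. Indeed, take a smooth $\varsigma:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$, and declare the curves
$$t\mapsto\big(t,\ \theta+\omega t,\ x+\varsigma(t)(f_\theta(x)-x)\big),\qquad 0\le t\le1,$$
to be orbits. Rotation numbers, mean motion, semiconjugacies and minimal sets pass from the map to the flow, so we work with maps. We write $f^n_\theta$ for the fibre maps of $F^n$.

\begin{lemma}\label{known}
Let $F$ be a map \eqref{map} with $\omega$ irrational.
\begin{itemize}
\item[(a)] $(f^n_\theta(x)-x)/n$ converges uniformly to a constant $\rho$.
\item[(b)] If $f^n_\theta(x)-x-n\rho$ is bounded for $n\ge0$ at one point $(\theta,x)$, then it is uniformly bounded.
\item[(c)] If in addition $\rho\notin\Q+\Q\omega$, then $F$ is semiconjugate on $\T^2$ to the translation by $(\omega,\rho)$. The semiconjugacy can be taken of the form $h(\theta,x)=(\theta,h_\theta(x))$, with each $h_\theta$ monotone of degree one.
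\end{itemize}
\end{lemma}
\begin{proof}
See \cite{Herman} for (a), \cite{SFGP,JS} for (b), and \cite{JS} for (c).
\end{proof}

\subsection{Words in conjugates of M\"obius maps}

Put $J=[-0.1,0.1]$ and $T_s(x)=x+s$. Let
$$Q_1(x)=x,\qquad Q_2(x)=\frac{x}{1+x/10},\qquad Q_3(x)=\frac{x}{1-x/10},\qquad R_a^s=Q_a^{-1}T_sQ_a.$$
The generators $\partial_x$ and $(1\pm x/10)^2\partial_x$ of these three flows span the Lie algebra of the real M\"obius group. Hence $(s_1,s_2,s_3)\mapsto R_1^{s_1}R_2^{s_2}R_3^{s_3}$ gives coordinates near the identity. In this coordinate patch fix a compact neighbourhood $\mathcal O=\mathcal O^{-1}$ of the identity. We take it so small that each of the three factors of any $R\in\mathcal O$ moves the points of $[-3,3]$ by less than $0.01$.

\begin{definition}
A \emph{chart} is a smooth diffeomorphism $\kappa$ of $\R$ equal to the identity outside $J$. A \emph{letter} is a map $\kappa^{-1}R\kappa$ on $[-2,2]$, where $\kappa$ is a chart and $R\in\mathcal O$. The coordinates of $R$ are its \emph{parameter}. A \emph{word} is a finite sequence of letters under which the successive images of $J$ lie in $[-0.5,0.5]$, the last image being $J$. We use the same symbol for a word and for the composed map of $J$. In a \emph{family of words}, the length and the charts are fixed and only the parameters vary.
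\end{definition}

Words can be concatenated and inverted.

\begin{lemma}\label{local}
Let $K,K'\subset J$ be compact intervals with $K\subset\operatorname{int}K'$. For M\"obius maps $R$ near the identity, there is a family of words equal to $R$ on $K$ and to the identity outside $K'$. Its parameters are smooth in $R$ and vanish at $R=\id$.
\end{lemma}
\begin{proof}
After enlarging $K$ slightly, it suffices to treat $R=R_a^s$. For a small $b>0$ there are charts $\kappa_1,\kappa_2$, supported in $\operatorname{int}K'$, such that $\kappa_1-bQ_a$ and $\kappa_2-2bQ_a$ are constant near $K$. For small $s$, the map
$$(\kappa_1^{-1}T_{2bs}\kappa_1)\circ(\kappa_2^{-1}T_{-2bs}\kappa_2)$$
equals $R_a^{2s}R_a^{-s}$ on $K$, and equals $T_{2bs}T_{-2bs}$ outside $K'$.
\end{proof}

A point of the convex open set
$$\Omega_d=\{e\in\R^{2d}:-0.1<e_1<\dots<e_{2d}<0.1\}$$
represents the $d$ disjoint intervals $[e_{2a-1},e_{2a}]$.

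\begin{lemma}\label{move}
Let $\mathcal C\subset\Omega_d$ be compact. There is a family of words $W(e,e')$, for $e,e'$ in a neighbourhood of $\mathcal C$, that maps each interval of $e$ affinely onto the corresponding interval of $e'$. Its parameters are smooth in $(e,e')$ and vanish when $e=e'$.
\end{lemma}
\begin{proof}
We may assume that $\mathcal C$ is convex. Apply Lemma \ref{local} to disjoint neighbourhoods of the $d$ intervals. It shows that every point of $\mathcal C$ has an open neighbourhood $N$ such that the assertion holds for $e,e'\in N$. Cover $\mathcal C$ by such sets $N_1,\dots,N_n$. Take smooth functions $\zeta_a\ge0$, compactly supported in $N_a$, whose sum is $1$ near $\mathcal C$.

If $|e'-e|$ is small enough, pass from $e$ to $e'$ through the points
$$e^{(a)}=e+(\zeta_1(e)+\dots+\zeta_a(e))(e'-e),\qquad 0\le a\le n.$$
For $e$ near the support of $\zeta_a$, both $e^{(a-1)}$ and $e^{(a)}$ lie in $N_a$, and we use the family belonging to $N_a$. Off that support the two points coincide, so the parameters extend smoothly by zero. For a general pair, divide the segment from $e$ to $e'$ into a fixed large number of equal parts.
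\end{proof}

The next lemma makes two reduced copies of a letter. The essential point is that it needs no rescaled version of the chart of that letter.

\begin{lemma}\label{copy}
Let $0<\delta\le0.01$, and put $\iota_a(x)=\delta(x+4a)$ for $a=0,1$. There is a finite set of charts $\mathcal K_\delta$ with the following property. For every chart $\kappa$ and for $R$ near the identity, there is a family of words $W_\kappa(R)$, with charts in $\mathcal K_\delta\cup\{\kappa\}$ and parameters smooth in $R$, such that
$$W_\kappa(R)\circ\iota_a=\iota_a\circ\kappa^{-1}R\kappa\quad\text{on }[-0.75,0.75],\qquad a=0,1.$$
Moreover, $W_\kappa(\id)$ is the identity map of $J$.
\end{lemma}
\begin{proof}
Write $\kappa^{-1}R\kappa=R\Gamma$, where $\Gamma=R^{-1}\circ(\kappa^{-1}R\kappa)$. The map $\Gamma$ consists of two letters, with charts $\id$ and $\kappa$, and it fixes every $x$ with $0.2\le|x|\le1$.

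By Lemma \ref{move}, some word sends $\iota_a(x)$ to $x/4$ for $|x|\le0.2$. Follow it by the dilation by $4$, written as a product of small dilations, and call the result $Z_a$. Then $Z_a(J)=[-0.4,0.4]$ and $Z_a\iota_a=\id$ on $[-0.2,0.2]$. Hence $Z_a^{-1}\Gamma Z_a$ is a word. It equals $\iota_a\Gamma\iota_a^{-1}$ on $\iota_a[-0.2,0.2]$ and is the identity elsewhere.

Follow this by the word from Lemma \ref{local} that equals $\iota_aR\iota_a^{-1}$ on $\iota_a[-0.75,0.75]$ and is the identity outside $\iota_a[-1,1]$. Do this for $a=0$ and then for $a=1$. All charts used, other than $\kappa$, depend only on $\delta$.
\end{proof}

\subsection{Realization of words by small steps}

\begin{lemma}\label{plug}
Let $W_\phi$ be a family of words whose parameter vector $s(\phi)$ is smooth and $1$-periodic. Let $I$ be a bounded open interval. For all small $\e>0$ there are letters $\Lambda_\theta$, $\theta\in I$, with the following properties.
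\begin{itemize}
\item[(a)] $I$ is divided into finitely many subintervals. On each of them $\Lambda_\theta$ uses a single chart of $W_\phi$, and its parameter is smooth in $\theta$ and vanishes near the endpoints. The $C^r$ norm of the parameter is at most
$$C_r\big(\sqrt\e+e^{-1/\sqrt\e}\e^{-r}\|s\|_r\big).$$
\item[(b)] Apply the letters $\Lambda_\theta$, $\theta\in I\cap\e(\phi+\Z)$, in order of increasing $\theta$ to a point $x\in J$. Then the point stays in $[-0.6,0.6]$ and ends at $W_\phi(x)$.
\end{itemize}
The bound on $\e$ and the constants $C_r$ depend only on the lengths of $I$ and of the words. The parameter of $\Lambda_\theta$ depends continuously on $s$ in the uniform norm.
\end{lemma}
\begin{proof}
Split each letter into its three factors and give each factor its own subinterval. It is then enough to realize one factor $\kappa^{-1}R_a^{s(\phi)}\kappa$. In the coordinate $\xi=Q_a\kappa(x)$, this is the translation by $s(\phi)$.

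Choose a smooth $w\ge0$, compactly supported in the subinterval and equal to $1$ on an open interval $I'$. Choose a smooth $\chi:\R\to[0,1]$ equal to $0$ to the left, and to $1$ to the right, of a compact part of $I'$. Put
$$\Phi_\theta(\xi)=e^{-w(\theta)/\sqrt\e}\big(\xi+\chi(\theta)s(\theta/\e)\big).$$
Let $\Lambda_\theta$ be $\Phi_{\theta+\e}\Phi_\theta^{-1}$ in the coordinate $\xi$. Since $s$ is $1$-periodic, for small $\e$ this is
$$\xi\mapsto e^{-(w(\theta+\e)-w(\theta))/\sqrt\e}\,\xi+e^{-1/\sqrt\e}\big(\chi(\theta+\e)-\chi(\theta)\big)s(\theta/\e).$$
This formula gives (a) and the continuity. Along $\e(\phi+\Z)$ the compositions telescope. A point starting at $\xi$ stays in the convex hull of $0$, $\xi$ and $\xi+s(\phi)$, and it ends at $\xi+s(\phi)$. By the definition of a word and the choice of $\mathcal O$, this gives (b).
\end{proof}

\subsection{An expansion of the rotation vector}

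Let $k\in\{1,2\}$ and $0<\eta_0\le1/4$. Call $(\omega,\rho)$ \emph{admissible} if there are integers $q_n\ne0,p_n,l_n,m_n$ and real numbers $\alpha_n,\beta_n,\eta_n$, with $(\alpha_0,\beta_0)=(\omega,\rho)$, such that for all $n\ge0$
\begin{gather}
\eta_{n+1}=q_n\alpha_n-p_n,\qquad \alpha_{n+1}=-1/\eta_{n+1},\qquad k\beta_n=m_n-l_n\alpha_n+\eta_{n+1}\beta_{n+1},\label{expand1}\\
0<\eta_{n+1}\le\eta_n/2,\qquad |l_n|\le|q_n|,\qquad |\beta_{n+1}|\le2,\qquad \log|q_n|\le C(\log\eta_n)^2,\label{expand2}
\end{gather}
where $C$ is independent of $n$.

\begin{lemma}\label{arith}
If $\omega$ is Diophantine, then $(\omega,\rho)$ is admissible for every $\rho$. If $\omega$ is irrational, then $(\omega,\rho)$ is admissible for uncountably many $\rho$.
\end{lemma}
\begin{proof}
Let $\omega$ be Diophantine, and suppose that $\alpha_n,\beta_n,\eta_n$ are defined. The number $\alpha_n$ is irrational. Take consecutive convergents $a/b$ and $a'/b'$ of $\alpha_n$ with $b\le6/\eta_n<b'$. The numbers $d=b\alpha_n-a$ and $d'=b'\alpha_n-a'$ have opposite signs, and
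$$|d'|<|d|,\qquad 1/(2b')<|d|<1/b'.$$
Put $(q_n,p_n)=\pm(3b+b',3a+a')$, with the sign that makes $\eta_{n+1}$ positive. Then
$$2|d|<\eta_{n+1}<3/b'<\eta_n/2,\qquad b'\le|q_n|\le4b'<12/\eta_{n+1}.$$
For $0\le l<b'$, the number $l\alpha_n$ is within $|d'|$ of $la'/b'$. These fractions give all multiples of $1/b'$ modulo $1$. So there are integers $0\le l_n<b'$ and $m_n$ with
$$|k\beta_n+l_n\alpha_n-m_n|\le1/(2b')+|d'|<\eta_{n+1}.$$
This defines $\beta_{n+1}\in[-1,1]$.

It remains to bound $q_n$. For $j<n$ we have $|q_j|+|p_j|\le C\eta_n^{-2}$. Hence $\alpha_n$ is a fractional linear function of $\omega$ with integer coefficients of size at most $\eta_n^{-C(n+1)}$. The same holds for the nonzero number $d$, with a larger $C$. The Diophantine condition then gives $|d|\ge\eta_n^{C(n+1)}$, again with a larger $C$. Since $|q_n|\le4/|d|$ and $n+1\le\log_2(1/\eta_n)$, the last bound in \eqref{expand2} follows.

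Now let $\omega$ be any irrational number. Dirichlet's theorem gives $q_n,p_n$ with $1\le|q_n|\le2/\eta_n$ and $0<q_n\alpha_n-p_n\le\eta_n/2$. Take $l_n=0$ and any sequence $m_n\in\{0,1\}$. The recursion $k\beta_n=m_n+\eta_{n+1}\beta_{n+1}$ has a solution with all $\beta_n\in[0,2]$, given by a convergent series. Since $m_n=\lfloor k\beta_n\rfloor$, different sequences give different values of $\rho=\beta_0$.
\end{proof}

\section{Renormalization of a model with holes}

Fix $k\in\{1,2\}$ and put $P=20$. In this section the base circle is $\R/P\Z$ and the fibre is $\R/4\Z$. All maps are lifted to $\R^2$.

\subsection{The model and the Renormalization Lemma}

For $j\in\Z$ define the \emph{slot} $Y_j$ to be $j+[-0.75,0.75]$ if $j$ is even, and $j+[-0.02,0.02]$ if $j$ is odd. Choose a smooth function $X$ with
$$X(x+2)=-X(x),\qquad |X'|\le\tfrac12,\qquad X(x)=\tfrac x2\ \text{ on }Y_0,\qquad X=\tfrac13\ \text{ on }Y_1.$$
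Choose a smooth $\mu:\R\to[-1,1]$ with $\mu(\theta+1)=-\mu(\theta)$, equal to $0$ on $[-0.1,0.1]$ and to $1$ on $[0.4,0.6]$, such that
\begin{equation}\label{balance}
A(\theta):=\int_0^\theta\log\Big(1+\frac{\mu(s)}2\Big)ds\le0\ \text{ on }[-\tfrac12,\tfrac12],\qquad A(\pm\tfrac12)=0.
\end{equation}
To obtain \eqref{balance}, let $\mu$ be first nonpositive and then nonnegative on each of $[-\frac12,0]$ and $[0,\frac12]$, and adjust the two integrals. There is room to do so because $0.1\log2<0.3\log\frac32$. The \emph{model} is the family of diffeomorphisms
$$g^0_\theta(x)=x+\mu(\theta)X(x).$$

The intervals $[i+0.45,i+0.55]$, $i\in\Z$, are called \emph{gates}. Let $U\subset\R^2$ be the union of the rectangles
\begin{align*}
&[i-0.55,\,i+0.55]\times[j-0.7,\,j+0.7],&& i\in\Z,\ j\equiv2i\pmod4,\\
&[i+0.45,\,i+0.55]\times Y_j,&& i\in\Z,\ j\text{ odd}.
\end{align*}
It is a closed proper subset of $\R^2$. A slot $Y_j$ is \emph{occupied} at $\theta$ if $U$ meets $\{\theta\}\times Y_j$. For $|\theta-i|<0.45$, the occupied slots are those with $j\equiv2i\pmod 4$. Over the gate in $[i,i+1]$, the model repels from the points $j\equiv2i$ and attracts to the points $j\equiv2i+2\pmod4$. Both the model and $U$ are invariant under translation by $(1,2)$ and by $(0,4)$.

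We perturb the model using a finite list of charts $\kappa_1,\dots,\kappa_d$. For $s=(s_1,\dots,s_d)\in(\R^3)^d$ near $0$, let $\mathcal D_s$ be the composition, in a fixed order, of the $d$ letters with charts $\kappa_a$ and parameters $s_a$. A \emph{control} is a smooth $P$-periodic function $u:\R\to(\R^3)^d$ that vanishes on the gates and satisfies $\|u\|_0\le\delta_0$.

Fix a smooth $\zeta$ supported in $(-1,1)$ and equal to $1$ on $Y_0$. For $|\theta-i|\le\frac12$, $j\equiv2i\pmod4$ and $|x|\le1$, put
$$D^u_\theta(j+x)=j+x+\zeta(x)\big(\mathcal D_{u(\theta)}(x)-x\big),$$
and let $D^u_\theta$ be the identity elsewhere. We always take $\delta_0$ so small that $D^u_\theta$ is a diffeomorphism and all partial compositions in $\mathcal D_{u(\theta)}$ map $[-0.7,0.7]$ into $Y_0$. Define
$$G_{\e,u}(\theta,x)=(\theta+\e,\ g^u_\theta(x)),\qquad g^u_\theta=g^0_\theta\circ D^u_\theta.$$
This smooth map commutes with the translations in $P\Z\times4\Z$.

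\begin{lemma}[\textbf{Renormalization Lemma}]\label{renorm}
There are a list of charts, constants $\delta,\delta_0,\e_*\in(0,0.01]$, and constants $C,C_r$ with the following property. Let $0<\e\le\e_*$ and $\alpha=-P/\e$. Let $q\ne0,p,l,m$ be integers such that
\begin{equation}\label{data}
0<\e':=P(q\alpha-p)\le\e_*,\qquad |l|\le|q|,\qquad |m-l\alpha|\le5.
\end{equation}
Then there are a real function $H_\phi(y)$, defined for $(Pq\phi,y)\in U$, and an operator $u'\mapsto u=\mathcal Iu'$ from controls to controls, continuous in the uniform norm, such that the following hold.
\begin{itemize}
\item[(1)] For every $r\ge0$,
$$\|u\|_r\le C_r\sqrt\e+C_r\,e^{-1/\sqrt\e}\,(|q|/\e)^r\,(1+\|u'\|_r).$$
\item[(2)] $|H_\phi(y)-(y-4l\phi)/k|\le C$. If $k=1$ and $Pq\phi\in[0,0.1]+P\Z$, then
$$\dist(H_\phi(y),4\Z)=\delta\dist(y,4\Z).$$
\item[(3)] Suppose that $(Pq\phi,y)$ and its image $(Pq\phi+\e',y^+)$ under $G_{\e',u'}$ both lie in $U$. Then the forward $G_{\e,u}$-orbit of $(\e\{\phi\},H_\phi(y))$ reaches the point
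$$\big(P+\e\{\phi+\alpha\},\ H_{\phi+\alpha}(y^++4m)\big).$$
Up to and including that point, it stays in $U$ and its second coordinate varies by at most $C$.
\end{itemize}
\end{lemma}

The rest of this section proves the lemma. We write $\vartheta=Pq\phi$ for the base variable of $G_{\e',u'}$. An orbit of $G_{\e,u}$ has \emph{phase} $\phi$ if its base points lie in $\e(\phi+\Z)$. All constants, including those in $O(\cdot)$, are independent of $\e,q,p,l,m$ and $u'$.

The plan is to place a small copy of the slots of $G_{\e',u'}$ inside one slot of $G_{\e,u}$, and to carry it through the $P$ gates in $[0,P]$.

\subsection{Cuts and arrangements}

A \emph{cut of twist $l$} is a sequence $c=(c_i)_{i\in\Z}$ in $\Z+\frac12$ such that
\begin{equation}\label{cut}
c_{i+Pq}=c_i+4l,\qquad \Big\lfloor\frac{c_{i-1}-2i}4\Big\rfloor=\Big\lfloor\frac{c_i-2i}4\Big\rfloor\qquad(i\in\Z).
\end{equation}
The second condition says that no slot occupied at $\vartheta=i$ has its index between $c_{i-1}$ and $c_i$. The $i$-th \emph{strip} of $c$ is the union of the $4k$ slots $Y_j$ with $c_i<j<c_i+4k$. Cuts of a given twist are preserved by taking minima, by adding multiples of $4$, and by shifting the index by an even integer.

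Put
$$b_i=2i+2-4\Big\lfloor i\Big(\frac12-\frac l{Pq}\Big)\Big\rfloor.$$
Then $b_i\equiv2i+2\pmod 4$, $b_{i+1}-b_i=\pm2$, $b_{i+Pq}=b_i+4l$, and $b_i-4li/(Pq)\in[2,6)$. It follows that
$$c_i=\tfrac14(3b_i+b_{i+1}),\qquad c_i^*=\tfrac14(b_i+3b_{i+1})$$
are cuts of twist $l$. From now on $c$ denotes this particular cut. The same construction works with $l-1$ and $l+1$ in place of $l$. We call the resulting versions of $c$ respectively $c^+$ and $c^-$. All other cuts below have twist $l$.

The cut $c^*$ is the preimage of $c$ in the following sense.

\begin{lemma}\label{preimage}
Let $\vartheta\in[i,i+1]$. Suppose that $(\vartheta,y)$ and its image $(\vartheta+\e',y^+)$ under $G_{\e',u'}$ lie in $U$. If $y$ is in the $i$-th strip of $c^*$, then $y^+$ is in the $i$-th strip of $c$.
\end{lemma}
\begin{proof}
Let $y\in Y_j$ and $y^+\in Y_{j^+}$. If $j$ is odd, then $\vartheta$ is in the gate, and $y$ moves by $\frac13$ into the adjacent slot with index $\equiv2i+2\pmod4$. If $j$ is even, then $|y^+-j|\le\frac98$, so $|j^+-j|\le1$. If $j\equiv2i+2\pmod4$, then in fact $j^+=j$. Indeed, either $\vartheta$ is in the gate, where this slot is contracted, or $\vartheta>i+0.55$, and then no odd slot is occupied at $\vartheta+\e'$.

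Now $c_i=b_i\pm\frac12$ and $c_i^*=b_i\pm\frac32$ with the same sign, and $b_i\equiv2i+2\pmod4$. So for every $n\in\Z$ we have $j>c_i^*+4n$ if and only if $j^+>c_i+4n$.
\end{proof}

Put $\bar c_i=c^*_{i+Pp}-4m$. By \eqref{data},
$$|\bar c_i-c_i|\le6+4|lp/q-m|\le30\le2kP.$$
Hence the cuts $c^{(\nu)}=\min(c+4k\nu,\ \bar c+2kP)$, $0\le\nu\le P$, satisfy
\begin{equation}\label{chain}
c^{(0)}=c,\qquad c^{(P)}=\bar c+2kP,\qquad c^{(\nu)}\le c^{(\nu+1)}\le c^{(\nu)}+4k.
\end{equation}

\begin{definition}
An \emph{arrangement} over a cut is a family of maps $E_{i,\phi}$, for $i\in\Z$ and $\vartheta=Pq\phi\in[i-0.1,i+1.1]$, from the $i$-th strip into $\operatorname{int}J$. Each map is strictly increasing and affine on each slot, and depends smoothly on $\phi$. We require that
\begin{itemize}
\item[(i)] $E_{i+Pq,\phi+1}(y+4l)=E_{i,\phi}(y)$;
\item[(ii)] $E_{i-1,\phi}=E_{i,\phi}$ on the occupied slots when $|\vartheta-i|\le0.1$.
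\end{itemize}
The images of the endpoints of the slots form a point of $\Omega_{4k}$. The arrangement is \emph{bounded} if this point stays in a compact subset of $\Omega_{4k}$ independent of the data, and its $r$-th derivative in $\phi$ is $O(|q|^r)$ for each $r$.
\end{definition}

By \eqref{cut} and (ii), we can drop the index $i$ on occupied slots. We then extend $E_\phi$ to all occupied slots by
\begin{equation}\label{equiv}
E_\phi(y+4k)=E_\phi(y)+4.
\end{equation}

\begin{lemma}\label{rearrange}
Let $E,E'$ be bounded arrangements over the same cut. There is a family of words $W_\phi$ with $W_\phi\circ E_\phi=E'_\phi$ on the occupied slots of the strip. Its length and charts are independent of the data. Its parameters are $1$-periodic in $\phi$ and have $C^r$ norm $O(|q|^r)$.
\end{lemma}
\begin{proof}
Take a smooth $2$-periodic function $w(\vartheta)\in[0,1]$ equal to $1$ on $[0.05,0.95]$ and to $0$ on $[1.05,1.95]$. Then $E''=(1-w)E+wE'$ is a bounded arrangement. Let $W(\cdot,\cdot)$ be the family from Lemma \ref{move} for a compact set serving all three arrangements.

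For $\vartheta\in[i-0.1,i+1.1]$ with $i$ even, use $W(E_{i,\phi},E''_{i,\phi})$. Near the ends of these intervals, and between them, $E''=E$. So the parameters extend smoothly by zero. By (ii), the resulting word takes $E$ to $E''$ on the occupied slots for all $\phi$. In the same way, the words $W(E''_{i,\phi},E'_{i,\phi})$ with $i$ odd take $E''$ to $E'$. Concatenate the two families. Periodicity follows from (i), because $Pq$ is even.
\end{proof}

We now define the initial and final arrangements. Let $\sigma(\vartheta)=b_i+2$ for $|\vartheta-i|\le0.45$, and interpolate across the gates with a fixed smooth step function. The derivatives of $\sigma$ of positive order are $O(1)$, and
$$\sigma(\vartheta+Pq)=\sigma(\vartheta)+4l,\qquad \sigma(Pq\phi)=4l\phi+O(1).$$
Put
\begin{align}
H_{i,\phi}(y)&=\delta\big(y-\sigma(\vartheta)\big)&&\text{over }c^{(0)},\label{H}\\
E^{\rm fin}_{i,\phi}(y)&=\delta\big(g^0_\vartheta(y)-2kP+4m-\sigma(\vartheta+Pq\alpha)\big)&&\text{over }c^{(P)}.\label{Efin}
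\end{align}
On the strips of all the cuts $c^{(\nu)}$ we have $y-\sigma(\vartheta)=O(1)$. By \eqref{data}, we also have $\sigma(\vartheta+Pq\alpha)-4m=\sigma(\vartheta)+O(1)$. Fix $\delta\le0.01$ so small that $|E^{\rm fin}_{i,\phi}|\le0.01$ and
\begin{equation}\label{delta}
\delta\,|y-\sigma(\vartheta)|\le0.01\quad\text{on the strips of all the cuts }c^{(\nu)}.
\end{equation}
The model is affine on every slot and has derivative at least $\frac12$ everywhere. Hence $H$ and $E^{\rm fin}$ are bounded arrangements.

For $|\vartheta-i|<0.45$, the occupied slots in the strip of $c$ have centres $\sigma(\vartheta)+4a$, $0\le a<k$. In the notation of Lemma \ref{copy},
\begin{equation}\label{Hiota}
H_\phi(\sigma(\vartheta)+4a+x)=\iota_a(x),\qquad x\in Y_0.
\end{equation}
Part (2) of Lemma \ref{renorm} follows from \eqref{equiv}, \eqref{H} and \eqref{Hiota}.

\subsection{Passage through a gate}\label{sec-gate}

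Fix $0\le\nu<P$. A slot $Y_j$ in the $i$-th strip of $c^{(\nu)}$ is called \emph{upper} if $j>c_i^{(\nu+1)}$, and \emph{lower} otherwise. At the gate in $[\nu,\nu+1]$, upper slots will jump upwards and lower slots downwards. In the following formulas, the upper sign refers to upper slots and the lower sign to lower slots.

For $y\in Y_j$ put
\begin{equation}\label{tauz}
\tau=\phi-\Big\{\frac{\nu+1/2}{\e}\Big\}+t_*\mp\Big\lfloor\frac{j-c_i^\pm}4\Big\rfloor,\qquad
z=\pm\frac23+\delta\big(y-\sigma(\vartheta)\big),
\end{equation}
where $t_*$ is an integer. Since $c^\pm$ has twist $l\mp1$, both quantities are invariant under
$$(i,j,\phi,y)\mapsto(i+Pq,\ j+4l,\ \phi+1,\ y+4l).$$
Since $j=4l\phi+O(1)$ and $c_i^\pm=4(l\mp1)\phi+O(1)$, we have $\tau-t_*=O(1)$. Fix $t_*$ so that $\tau\ge6$ always. Then fix $L>0$ so that $e^{-L}2^{\tau+2}\le0.1$ always. Define
\begin{equation}\label{inout}
e^{\rm in}=\Big(\frac23\Big)^{\tau}z,\qquad e^{\rm out}=e^{-L}\,2^{\tau+2}\Big(\frac32z\mp\frac53\Big).
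\end{equation}
Let $E^{\rm in,\nu}_{i,\phi}$ send $y$ to $e^{\rm in}$. Let $E^{\rm out,\nu}_{i,\phi}$ send $y$ to $e^{\rm out}$ if the slot is upper, and send $y+4k$ to $e^{\rm out}$ if it is lower. By \eqref{chain}, the domain of the latter map is the $i$-th strip of $c^{(\nu+1)}$.

\begin{lemma}\label{inoutlemma}
$E^{\rm in,\nu}$ and $E^{\rm out,\nu}$ are bounded arrangements over $c^{(\nu)}$ and $c^{(\nu+1)}$ respectively.
\end{lemma}
\begin{proof}
On the upper slots $\tau$ is nonincreasing in $j$. There $e^{\rm in}$ is positive and increasing in $y$, while $e^{\rm out}$ is negative and increasing. On the lower slots $\tau$ is nondecreasing in $j$. There $e^{\rm in}$ is negative and increasing, while $e^{\rm out}$ is positive and increasing. The lower slots come first in the strip of $c^{(\nu)}$, and their translates come last in the strip of $c^{(\nu+1)}$. So both maps are increasing.

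They are affine on each slot and have modulus at most $0.07$. Since $\tau$ is bounded, the images of consecutive endpoints are separated by a fixed positive distance. The derivative bounds are clear from \eqref{tauz}. Property (i) is the invariance noted above. Property (ii) follows from \eqref{cut}, applied to $c^{(\nu)}$, $c^{(\nu+1)}$ and $c^\pm$.
\end{proof}

Choose a smooth nonincreasing $\chi$ equal to $1$ for $\theta\le-0.44$ and to $0$ for $\theta\ge-0.41$. On $[-0.6,0.6]$ put
$$B(\theta)=A(\theta)/\e+L\chi(\theta).$$
On $[-0.55,0.55]$, the function
\begin{equation}\label{dilation}
\lambda(\theta)=B(\theta+\e)-B(\theta)-A'(\theta)
\end{equation}
is $O(\e)$ in each $C^r$ norm. It vanishes for $|\theta|\le0.09$ and for $|\theta|\ge0.45$.

The identity will be one of our charts. For every integer $\nu$ and for $0.08\le|\theta-\nu|\le0.5$, we define $u(\theta)$ so that the letter in this chart is the dilation by $e^{\lambda(\theta-\nu)}$ and all other letters are trivial. Then
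\begin{equation}\label{linear}
g^u_\theta(j+x)=j+e^{B(\theta-\nu+\e)-B(\theta-\nu)}x
\end{equation}
whenever $0.08\le|\theta-\nu|\le0.55$, $j\equiv2\nu\pmod4$ and $|x|\le0.7$.

\begin{lemma}\label{gate}
Let $\e_*$ be small, let $0\le\nu<P$, and let $y$ lie in a slot occupied at $Pq\phi$. Suppose that an orbit of phase $\phi$ has height $2\nu+E^{\rm in,\nu}_\phi(y)$ when $\theta\in[\nu+0.08,\nu+0.09]$. Then it has height $2\nu+2+E^{\rm out,\nu}_\phi(y)$ when $\theta\in[\nu+0.91,\nu+0.92]$. In between it stays in $U$, and its height varies by at most $4$.
\end{lemma}
\begin{proof}
By \eqref{equiv} we may take $y$ in the strip of $c^{(\nu)}$. By \eqref{tauz}, the number $\theta^*=\nu+\frac12+\e\tau$ lies in $\e(\phi+\Z)$. For small $\e_*$, the points $\theta^*$, $\theta^*+\e$ and $\theta^*+2\e$ lie in the gate.

By \eqref{linear}, the height at $\theta\le\theta^*$ is $2\nu+e^{B(\theta-\nu)}e^{\rm in}$. Indeed, $B\le0$ on $[0,\frac12]$ by \eqref{balance}, and afterwards $B$ increases to $B(\theta^*-\nu)=\tau\log\frac32$. So the distance from $2\nu$ never exceeds $|z|<0.7$, and the height at $\theta^*$ is $2\nu+z$.

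By \eqref{delta}, the next height $2\nu+\frac32z$ lies in $Y_{2\nu\pm1}$. The height after that is
$$2\nu+\tfrac32z\pm\tfrac13=2\nu\pm2+\big(\tfrac32z\mp\tfrac53\big),\qquad\text{where }\big|\tfrac32z\mp\tfrac53\big|<0.7.$$
Now $B(\theta^*+2\e-\nu-1)=L-(\tau+2)\log2$. By \eqref{linear} with $\nu+1$ in place of $\nu$, the later heights are
$$2\nu\pm2+e^{B(\theta-\nu-1)}e^{\rm out}.$$
They stay within $0.7$ of $2\nu\pm2$, because $B$ decreases on $[-0.5,-0.4]$ and is nonpositive on $[-0.4,0]$. Since $B=0$ on $[-0.1,0]$, the final height is $2\nu\pm2+e^{\rm out}$. By \eqref{equiv}, this equals $2\nu+2+E^{\rm out,\nu}_\phi(y)$ for either sign.
\end{proof}

\subsection{Proof of the Renormalization Lemma}

\begin{proof}[Proof of Lemma \ref{renorm}]
First, we choose the charts. Lemma \ref{rearrange} gives families of words for the $P+1$ changes of arrangement
\begin{equation}\label{changes}
H\to E^{\rm in,0},\qquad E^{\rm out,\nu-1}\to E^{\rm in,\nu}\quad(0<\nu<P),\qquad E^{{\rm out},P-1}\to E^{\rm fin}.
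\end{equation}
Let $\kappa_1,\dots,\kappa_d$ consist of the charts of these families, the charts in $\mathcal K_\delta$, and the identity. The arrangements and the constants $\delta,t_*,L$ were defined without reference to the list, so this choice is not circular. Take $\delta_0$ so small that Lemma \ref{copy} applies to every $\kappa_a$ and every parameter of size at most $\delta_0$.

Second, we copy the perturbation $u'$. Apply Lemma \ref{copy} to each of the $d$ letters of $\mathcal D_{u'(Pq\phi)}$, and concatenate. This gives a family of words $V_\phi$ that uses only charts from our list. Its parameters are $1$-periodic in $\phi$, with $C^r$ norm at most $C_r|q|^r(1+\|u'\|_r)$. For $(\vartheta,y)\in U$ with $y$ in the strip of $c$,
\begin{equation}\label{copied}
V_\phi(H_\phi(y))=H_\phi(\tilde y),\qquad\text{where }\tilde y=D^{u'}_\vartheta(y).
\end{equation}
Outside the gates this follows from \eqref{Hiota}. On the gates, both $V_\phi$ and $D^{u'}_\vartheta$ are the identity. Note that $\tilde y$ lies in the same slot as $y$.

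Third, we complete the definition of $u$ on $[0,P]$. Using Lemma \ref{plug}, we realize
\begin{itemize}
\item on $(0.01,0.08)$, the word $V_\phi$ followed by the first change in \eqref{changes};
\item on $(\nu+0.01,\nu+0.08)$, $0<\nu<P$, the change $E^{\rm out,\nu-1}\to E^{\rm in,\nu}$;
\item on $(P-0.08,P-0.01)$, the last change in \eqref{changes}.
\end{itemize}
On these intervals the model is the identity. We let the component of $u(\theta)$ belonging to the chart of $\Lambda_\theta$ be the parameter of $\Lambda_\theta$, and set the other components to zero. We put $u=0$ wherever it has not yet been defined, and extend it $P$-periodically.

Lemma \ref{plug}(a) and the bound on \eqref{dilation} give part (1). The case $r=0$ shows that $\|u\|_0\le\delta_0$ if $\e_*$ is small. So $u$ is a control. It depends continuously on $u'$ by Lemma \ref{plug}. Part (2) was proved above.

Finally, we prove part (3). The orbit of $(\e\{\phi\},H_\phi(y))$ has phase $\phi$. Apply \eqref{copied}, and then Lemma \ref{plug}(b) and Lemma \ref{gate} alternately. By \eqref{equiv}, these statements extend from the strips to all occupied slots. They show that the orbit stays in $U$, that its height varies by $O(1)$, and that it arrives in $[P,P+\e)$ at height $2P+E^{\rm fin}_\phi(\tilde y)$. Since $P=-\e\alpha$, its base point is then $P+\e\{\phi+\alpha\}$.

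To identify this height, let $\vartheta\in[i,i+1]$. By \eqref{equiv} we may take $y$ in the $i$-th strip of $\bar c$. Then \eqref{equiv} and \eqref{Efin} give
$$2P+E^{\rm fin}_\phi(\tilde y)=E^{\rm fin}_\phi(\tilde y+2kP)=\delta\big(y^++4m-\sigma(\vartheta+Pq\alpha)\big).$$
By Lemma \ref{preimage}, applied at $(\vartheta+Pp,y+4m)$, the point $y^++4m$ lies in the strip of $c$ with index $i+Pp$. Also $\vartheta+Pq\alpha=\vartheta+Pp+\e'$. By \eqref{H}, the height is therefore $H_{\phi+\alpha}(y^++4m)$.
\end{proof}

\section{Minimal sets of smooth forced circle flows}

\subsection{Non-minimal flows}

Fix $k\in\{1,2\}$ and put $\eta_0=\e_*/P$. Let $(\omega,\rho)$ be admissible, and put $\e_n=P\eta_n$. For $n\ge1$, the data $(\e_n,q_n,p_n,l_n,m_n)$ satisfy \eqref{data}, with $\alpha=\alpha_n$ and $\e'=\e_{n+1}$. Let $\mathcal I_n$ and $H^n$ be given by Lemma \ref{renorm}.

\begin{lemma}\label{infinite}
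There are controls $u_n$, $n\ge1$, such that $u_n=\mathcal I_nu_{n+1}$ for all $n$.
\end{lemma}
\begin{proof}
By Lemma \ref{renorm}(1) and \eqref{expand2},
$$\|\mathcal I_nu'\|_r\le\gamma_{r,n}(1+\|u'\|_r),\qquad\text{where }\lim_{n\to\infty}\gamma_{r,n}=0\text{ for each }r.$$
Put $u_N^N=0$ and $u_n^N=\mathcal I_nu_{n+1}^N$ for $1\le n<N$. Choose $n_r$ so that $\gamma_{r,n}\le\frac12$ for $n\ge n_r$. Then $\|u_n^N\|_r\le1$ for $n_r\le n\le N$. Finitely many further applications of the estimate show that $\sup_N\|u_n^N\|_r<\infty$ for all $n$ and $r$.

By the Arzel\`a--Ascoli theorem and a diagonal argument, there is a subsequence of $N$ along which every $u_n^N$ converges in $C^\infty$ to a control $u_n$. The continuity of $\mathcal I_n$ gives the assertion.
\end{proof}

Write $G_n=G_{\e_n,u_n}$. Define a smooth map $F$ of the form \eqref{map} by
\begin{equation}\label{F}
f_\theta(x)=\frac1{4k}\Big(g^{u_1}_{Pq_0\theta}(4kx+4l_0\theta)+4m_0-4l_0(\theta+\omega)\Big).
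\end{equation}
The covering
$$\pi:\T^2\to(\R/P\Z)\times(\R/4\Z),\qquad \pi(\theta,x)=(Pq_0\theta,\ 4kx+4l_0\theta),$$
satisfies $\pi\circ F=G_1\circ\pi$. The set $\pi^{-1}(U)$ is a closed proper subset of $\T^2$.

A \emph{segment of level $n$} is a finite orbit segment of $G_n$ in $U\subset\R^2$ with at least one step. Its \emph{deviation} is the oscillation of $x-4\beta_n\theta/P$ along it.

Let $(\vartheta_t,y_t)_{0\le t\le T}$ be a segment of level $n+1$, where $n\ge1$. Put
\begin{equation}\label{lift}
\phi_t=\frac{\vartheta_0}{Pq_n}+t\alpha_n,\qquad x_t=H^n_{\phi_t}(y_t+4m_nt).
\end{equation}
Then $Pq_n\phi_t=\vartheta_t+tPp_n$. By Lemma \ref{renorm}(3) and periodicity, the points
\begin{equation}\label{marks}
(tP+\e_n\{\phi_t\},\ x_t),\qquad 0\le t\le T,
\end{equation}
are joined by a segment of level $n$. We call it the \emph{unfolding} of the given segment. It has at least $T/\eta_n-1\ge2T$ steps.

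\begin{lemma}\label{orbit}
The map $F$ has rotation number $\rho$ and has a forward orbit contained in $\pi^{-1}(U)$. If $k=2$, then $F$ has mean motion.
\end{lemma}
\begin{proof}
By \eqref{lift}, Lemma \ref{renorm}(2) and \eqref{expand1},
$$x_t-4\beta_nt=\frac1k\big(y_t-4\eta_{n+1}\beta_{n+1}t\big)+\mathrm{const}+O(1).$$
Between consecutive points \eqref{marks} the height varies by $O(1)$, and $|\beta_n|\le2$. Hence unfolding a segment of deviation $\Delta$ gives a segment of deviation at most $\Delta/k+C'$, where $C'$ is independent of $n$.

Start at level $N$ with the one-step segment from $(0,0)$ to $(\e_N,0)$, and unfold it down to level $1$. The result $(\vartheta_t,y_t)$ has at least $2^{N-1}$ steps. Its deviation is $O(1)$ if $k=2$, and $O(N)$ if $k=1$. By \eqref{F}, the points
$$\theta_t=\frac{\vartheta_0}{Pq_0}+t\omega,\qquad x_t=\frac{y_t+4m_0t-4l_0\theta_t}{4k}$$
form an orbit segment of $F$ in $\pi^{-1}(U)$. By \eqref{expand1},
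$$x_t-\rho t=\frac1{4k}(y_t-4\eta_1\beta_1t)+\mathrm{const}.$$
Let $N\to\infty$. Lemma \ref{known}(a) shows that the rotation number is $\rho$. Any accumulation point in $\T^2$ of the initial points has its forward orbit in $\pi^{-1}(U)$. If $k=2$, then $x_t-\rho t$ is bounded along this orbit, and Lemma \ref{known}(b) applies.
\end{proof}

Let $M$ be a minimal set of $F$ in the closure of the orbit just constructed. Then $M\subset\pi^{-1}(U)$, so $M\ne\T^2$.

\begin{proof}[Proof of Theorem \ref{thm-bounded}]
Take $k=2$. The pair $(\omega,\rho)$ is admissible by Lemma \ref{arith}. Part (1) follows from Lemmas \ref{orbit} and \ref{known}(c), and we have seen that $F$ is not minimal.

The semiconjugacy $h$ maps every minimal set onto $\T^2$. So $h_\theta$ maps the fibre $M_\theta$ onto the circle, and $M_\theta$ is uncountable. Since $h_\theta$ is monotone, all but countably many points have a single preimage under it. Such a preimage belongs to every minimal set. Hence $M$ is the only minimal set, and it is an almost one-to-one extension of the translation, that is, almost automorphic.

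These properties pass to the flow. Its minimal set is not the whole space and has no finite fibre. By the trichotomy of Huang and Yi \cite{HY} stated in the introduction, it is Cantorian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unbounded}]
Take $k=1$. The pair $(\omega,\rho)$ is admissible, and $F$ has rotation number $\rho$. We claim that
\begin{equation}\label{pinch}
\inf_\theta\operatorname{diam}M_\theta=0.
\end{equation}
Fix $N$ and put $I_N=(0,\e_N)$. For $n=N-1,\dots,1$ choose a nonempty open interval $I_n\subset(0,\e_n)$ such that $Pq_n\theta/\e_n\in I_{n+1}+P\Z$ for $\theta\in I_n$.

The points of $U$ over $I_N+P\Z$ have heights within $1$ of $4\Z$. On an unfolded segment of level $n$, every point over $I_n+P\Z$ is one of the points \eqref{marks}. By Lemma \ref{renorm}(2), each unfolding therefore multiplies this bound by $\delta$. So on every segment of level $1$ unfolded from level $N$ or deeper, the points over $I_1+P\Z$ have heights within $\delta^{N-1}$ of $4\Z$. Since $I_1$ is open, the same is true of $\pi(M)$. As $k=1$, the map $\pi$ is injective on fibres, and \eqref{pinch} follows.

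If $F$ had mean motion, the semiconjugacy of Lemma \ref{known}(c) would map each $M_\theta$ onto the circle. By uniform continuity, this contradicts \eqref{pinch}.

The function $\theta\mapsto\operatorname{diam}M_\theta$ is upper semicontinuous, so it is continuous at a residual set of points. If it were positive at one of them, it would have a positive lower bound on an interval. Finitely many iterates of that interval cover the base, so it would have a positive lower bound everywhere. This again contradicts \eqref{pinch}. Hence $M_\theta$ is a single point for a residual set of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-all}]
The two preceding proofs use only admissibility and nonresonance. Lemma \ref{arith} gives uncountably many admissible $\rho$, and $\Q+\Q\omega$ is countable.
\end{proof}

\subsection{Minimality at generic frequencies}

\begin{proof}[Proof of Theorem \ref{thm-generic}]
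Fix an irrational $\rho$. For $n\ge1$, let $S_n$ be the set of irrational $\omega$ for which some $C^2$ map \eqref{map} has rotation number $\rho$, satisfies
$$|\partial_\theta f|\le n,\qquad |\partial_x\log\partial_xf|\le n,$$
and has a nonempty compact invariant set in $\T^2$ that misses an open ball of radius $1/n$. It suffices to prove that each $S_n$ is nowhere dense. We show that its closure contains no reduced fraction $p/q$ with $q>n$.

Suppose that $\omega_j\in S_n$ tend to such a fraction, and let $F_j$ and $K_j$ be the corresponding maps and sets. For each $j$ and each $N\ge1$, there is a point at which the fibre displacement of $F_j^N$ equals $N\rho$. Otherwise, by connectedness and compactness, the displacement would be uniformly larger or uniformly smaller than $N\rho$, and the rotation number would not be $\rho$.

In particular the displacements of the maps $F_j$ are uniformly bounded. Along a subsequence, $F_j$ converges uniformly to a skew product $F$ over the rotation by $p/q$. Its fibre maps $f_\theta$ are $C^1$ diffeomorphisms with $\log f_\theta'$ Lipschitz. We may also assume that $K_j\to K$ in the Hausdorff metric. Then $F(K)\subset K$, the set $K$ meets every fibre, and $K$ misses an open ball of radius $1/n$.

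For each $N$, passing to the limit gives a point $(\theta_N,x_N)$ with
$$(f^q_{\theta_N})^N(x_N)-x_N=Nq\rho.$$
So the circle map $f^q_{\theta_N}$ has rotation number within $1/N$ of $q\rho$. At an accumulation point $\theta$ of the $\theta_N$, the map $f^q_\theta$ has the irrational rotation number $q\rho$. Denjoy's theorem applies to $C^1$ circle diffeomorphisms whose derivative has bounded variation, so $f^q_\theta$ is minimal. Hence $K$ contains the whole fibre over each point of $\theta+\frac1q\Z$. Since $q>n$, one of these fibres meets the omitted ball, a contradiction.
\end{proof}

\section{An example for parabolic equations on the circle}

Consider
\begin{equation}\label{pde}
u_t=u_{xx}+f(t,\omega t,x,u,u_x),\qquad x\in\R/2\pi\Z,
\end{equation}
where $f$ is $1$-periodic in its first two arguments, and its skew-product semiflow over $\T^2$. When $f$ does not depend on $x$, the phase equation obtained in \cite{SWZ} has the form $\dot c=G(t)$. Once $f$ depends on $x$, the phase can enter the right-hand side. For time-periodic equations, Denjoy's theorem still excludes Cantor minimal sets on a smooth invariant circle. This is no longer so with two frequencies. We use the embedding idea of Sandstede and Fiedler \cite{SF}.

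\begin{corollary}
For every irrational $\omega$ there is a smooth $f$ such that the semiflow of \eqref{pde} leaves the smooth three-torus
$$\{\cos(\,\cdot+2\pi c):c\in\T\}\times\T^2$$
invariant, and the unique minimal set in this torus is Cantorian.
\end{corollary}
\begin{proof}
By Theorem \ref{thm-all} there is a function $v$ with the properties in Theorem \ref{thm-bounded}. Choose a smooth compactly supported $V:\T^2\times\mathbb C\to\R$ with $V(\theta_1,\theta_2,e^{2\pi \mathrm i c})=v(\theta_1,\theta_2,c)$, and put
$$f(\theta_1,\theta_2,x,u,p)=u+2\pi p\,V\big(\theta_1,\theta_2,e^{-\mathrm ix}(u-\mathrm ip)\big).$$
For $u=\cos(x+2\pi c(t))$ we have
$$u_{xx}+u=0,\qquad e^{-\mathrm ix}(u-\mathrm iu_x)=e^{2\pi \mathrm ic},\qquad u_t=2\pi\dot c\,u_x.$$
So $u$ is a solution exactly when $\dot c=v(\theta_1,\theta_2,c)$. The flow on the torus is therefore \eqref{flow}.
\end{proof}

\end{document}
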